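\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\A}{{\mathcal A}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\C}{{\mathbf C}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\Qbar}{{\overline{\Q}}}
\newcommand{\Xbar}{{\overline{X}}}
\newcommand{\hh}{{\hat h}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\tors}{_{\operatorname{tors}}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{conj}{Conjecture}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\begin{document}

\title[Mordell-Lang plus relative Manin-Mumford]
{Mordell-Lang plus Bogomolov\\ plus relative Manin-Mumford}
\author{Claude}
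\date{Autonomous unpublished manuscript}

\maketitle

\section{Theorem}

Fix an embedding $\Qbar \subset \C$; varieties are irreducible and defined over $\Qbar$. Let $G$ be an abelian variety of dimension $n$, and let $\hh_G$ be the N\'eron-Tate height of a symmetric very ample line bundle $H$ on $G$. Let $\Gamma$ be the division group of a finitely generated subgroup of $G(\Qbar)$, and put
$$\Gamma_\epsilon := \{\, \gamma+z \mid \gamma \in \Gamma,\ \hh_G(z) \le \epsilon \,\}.$$
Let $\A \to S$ be an abelian scheme of relative dimension $g$ over a smooth variety of any dimension, and let $\A\tors$ be the set of torsion points of its fibers above $S(\Qbar)$. We view $G \times \A$ as an abelian scheme over $S$.

A subvariety $X$ of an abelian scheme, dominating the base, is said to {\em generate} if its generic point lies in no proper algebraic subgroup of the geometric fiber containing it. Locally on the base, the coordinates of a point with respect to a basis of periods define a real analytic map, the {\em Betti map}. The {\em Betti rank} $r(X)$ is half the largest real rank of this map on the smooth locus of $X$. Thus $r(X) \le \dim X$.

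\begin{theorem}
\label{main}
Let $X \subseteq G \times \A$ be a closed subvariety dominating $S$, such that $X-\gamma$ generates for every $\gamma \in \Gamma$. If $\dim X < n+g$, then for some $\epsilon>0$ the set
$$X(\Qbar) \cap (\Gamma_\epsilon \times \A\tors)$$
is not Zariski dense in $X$. More precisely, this set is dense for all $\epsilon>0$ if and only if $r(X)=n+g$.
\end{theorem}

The two extreme cases are well known. When $S$ is a point and $\A=0$, we recover ``Mordell-Lang plus Bogomolov'' for abelian varieties, due to Poonen~\cite{poonen} and Zhang~\cite{zhangdivision} and extended to semiabelian varieties by R\'emond~\cite{remond}. It contains the theorems of Faltings on rational points and of Ullmo and Zhang on small points. When $G=0$, we recover the ``relative Manin-Mumford conjecture'' over $\Qbar$: a generating subvariety of $\A$ with dense torsion points has dimension at least $g$. Its first cases are due to Masser and Zannier~\cite{mz}, and the general case to Gao and Habegger~\cite{gh}. Applied to the two projections of $X$, these theorems show that density forces $\dim X \ge \max(n,g)$. The content of Theorem~\ref{main} is that the maximum can be replaced by the sum.

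With $\Gamma$ in place of $\Gamma_\epsilon$, Theorem~\ref{main} is the Mordell-Lang statement for an abelian scheme and a group of constant sections. It is a case of Pink's conjecture~\cite{pink}, which was known when $X$ is a curve by work of Barroero and Capuano~\cite{bc}. In higher dimension, the bounded height theorem of Ge~\cite{ge} applies away from an anomalous locus (see also~\cite{bcgt}), but that locus is everything once generators of $\Gamma$ are adjoined to $X$ as constant coordinates. The recent proof of the abelian Zilber-Pink conjecture~\cite{openai} treats a fixed abelian variety. The uniform and geometric forms of Mordell-Lang~\cite{ggk},\cite{hly},\cite{liu} describe one fiber at a time, and allow exceptional points in every fiber.

Here is a consequence for rational points. Say that an abelian scheme has {\em no constant part} if its geometric generic fiber has no nonzero isogeny factor defined over $\Qbar$.

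\begin{cor}
\label{rational}
Let $\A \to X$ be an abelian scheme of relative dimension $g$ with no constant part, and let $P$ be a generating section. Let $y: X \to G$ be a morphism with $\dim X - \dim y(X) < g$, and let $k$ be a number field over which $G$ is defined. Then the points $x \in X(\Qbar)$ such that $y(x) \in G(k)$ and $P(x)$ is torsion are not Zariski dense.
\end{cor}

For instance, let $\mathcal C$ be a family of curves of genus at least $3$ over an open subset of $G$, whose Jacobian has no constant part. The pairs of algebraic points with torsion difference, taken on all the $k$-rational fibers together, are not dense in $\mathcal C \times_G \mathcal C$.

We will deduce Theorem~\ref{main} from its two extreme cases and the following statement, in which the points of $\A$ need only be small. We write $\hh$ for a fiberwise N\'eron-Tate height on $\A$, and $r(P)$ and $r(y,P)$ for the Betti ranks of the sections $P$ of $\A$ and $(y,P)$ of $G \times \A$.

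\begin{theorem}
\label{small}
Let $X$ be a smooth variety, $y: X \to G$ a dominant morphism, and $\A \to X$ an abelian scheme of relative dimension $g$ with no constant part. Let $P$ be a section with $r(P)=g$. If $r(y,P)<n+g$, then for some $\epsilon>0$ the set
$$\{\, x \in X(\Qbar) \mid y(x) \in \Gamma_\epsilon,\ \hh(P(x)) \le \epsilon \,\}$$
is not Zariski dense in $X$.
\end{theorem}

The proof combines the Betti form of $P$ with the consecutive differences of $y$ on a power of $X$. Gao's formula for the Betti rank~\cite{gao} shows that in a minimal counterexample the resulting form is somewhere positive. Points of large height are then excluded by the method of Vojta~\cite{vojta} and Faltings~\cite{faltings}. Since $\hh \circ P$ is not a Weil height, we approximate it as Dimitrov, Gao and Habegger do~\cite{dgh}, and we must make the gain in Vojta's method independent of the approximation. Points of bounded height are excluded by equidistribution and the diagonal argument of Ullmo~\cite{ullmo} and Zhang~\cite{zhangsmall}. That argument gives nothing when $\dim X=g$. There we use monodromy, after separating holomorphic and antiholomorphic variables as in~\cite{acz} and~\cite{kuhneelliptic}. The division into these two ranges of heights, and the use of auxiliary subvarieties of least dimension, occur also in~\cite{openai}.

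The last section states the general conjecture of which Theorem~\ref{main} is a case, and says what remains unproved.

\section{Proof}

Until the proof of Theorem~\ref{main}, we let $X$, $y$, $\A$, $P$ be as in the first two sentences of Theorem~\ref{small}, and put $d=\dim X$. Since $r(P)=g$, the section $P$ generates. We may assume $n \ge 1$, and we may replace $X$ by a finite \'etale cover of a dense open subset whenever convenient. Thus we assume that all abelian subvarieties of the geometric generic fiber come from abelian subschemes of $\A$. Fix a projective compactification $\Xbar$ to which $y$ extends, a very ample line bundle $N$ on $\Xbar$, and the height $h=1+h_N \ge 1$. Fix also an immersion $\A \hookrightarrow \PP^p$ such that $\OO(1)$ is symmetric on the fibers, and use it to define $\hh$; any two choices give comparable heights.

Let $\theta$ be the invariant K\"ahler form in the class of $H$. The Betti form of $\OO(1)$ is a smooth semipositive $(1,1)$-form on $\A(\C)$, which $[q]^*$ multiplies by $q^2$. In Betti coordinates it is the constant symplectic form of the polarization~\cite[Section~2]{dgh}. Let $\omega$ be its pullback by $P$, and let $\beta$ be the Betti map of $P$. The kernel of $\omega$ is the kernel of $d\beta$.

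Because $\A$ has no constant part, an abelian subscheme of $G \times \A$ is a product $B \times \B$. We write $\dim \B$ for the relative dimension. A polarization and a level structure on $\A/\B$ give a morphism
$$\iota_{B,\B}: X \longrightarrow (G/B) \times \mathfrak A,$$
induced by $(y,P)$, where $\mathfrak A$ is a universal abelian variety. Let $X_{B,\B}$ be the closure of its image. Since $(y,P)$ generates, Gao's theorem~\cite[Theorem~1.1]{gao} says that
\begin{equation}
\label{gao}
r(y,P) = \min_{B,\B} \left( \dim X_{B,\B} + \dim B + \dim \B \right).
\end{equation}
The Betti map of $(y,P)$, followed by projection modulo $B \times \B$, factors through $X_{B,\B}$. Hence
\begin{equation}
\label{quotient}
r(X_{B,\B}) \ge r(y,P) - \dim B - \dim \B.
\end{equation}
In particular $r(X_{B,\B})=\dim X_{B,\B}$ if $(B,\B)$ attains the minimum.

Put $m=n+1$. A subscript $j$ will denote pullback from the $j$-th factor of $X^m$. For $t \in \R^{m-1}$, define
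$$\Omega_t = \sum_{j=1}^m \omega_j + \sum_{j=1}^{m-1} t_j\, (y_j-y_{j+1})^* \theta,$$
and write $\Omega$ for $\Omega_{(1,\dots,1)}$.

\begin{lemma}
\label{positive}
Suppose that $r(y,P)=d$, and that the minimum in~\eqref{gao} is attained only at $(0,0)$. Then $\Omega$ is positive definite at some point of $X(\C)^m$.
\end{lemma}

\begin{proof}
Choose a small open set $U \subset X(\C)$ on which $(y,\beta)$ is an immersion and $\beta$ is a submersion. For $x \in U$, the map $dy$ identifies $\ker d\beta_x$ with a complex subspace $W_x$ of $\Lie G$. The kernel of $\Omega$ at $(x_1,\dots,x_m) \in U^m$ is identified with $\bigcap_j W_{x_j}$. Since $\bigcap_{x \in U} W_x$ is already the intersection of at most $n$ of the $W_x$, it suffices to show that it is zero. Suppose that it contains $v \ne 0$, and let $\xi(x) \in \ker d\beta_x$ be the vector above $v$.

Apply Gao's theorem on $X^m$ to the section of $(G^m/\Delta) \times \prod_j \A_j$ given by the $y_j$ and $P_j$, where $\Delta$ is the diagonal. No two of these $m+1$ factors have a common geometric isogeny factor, since it would be constant. So the section generates, and the minimum is attained at a subscheme of the form $(C/\Delta) \times \prod_j \B_j$. Let $\iota$ be the corresponding map on $X^m$, and let $d^*$ be the dimension of its image. As $\Omega$ is degenerate throughout $U^m$,
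\begin{equation}
\label{degenerate}
d^* + \dim C - n + \sum_j \dim \B_j < md.
\end{equation}

Let $B_j$ be the identity component of the $j$-th projection of $C \cap (0^{j-1} \times G^{m-j+1})$. Then $\sum \dim B_j = \dim C$. If $(w_1,\dots,w_m) \in \ker d\iota$ and $w_1=\dots=w_{j-1}=0$, then $w_j \in \ker d\iota_{B_j,\B_j}$. Counting dimensions at a general point gives $d^* \ge \sum \dim X_{B_j,\B_j}$. Therefore~\eqref{degenerate} implies
$$\sum_j \left( \dim X_{B_j,\B_j} + \dim B_j + \dim \B_j \right) < md+n.$$
Each term is at least $d$, and at least $d+1$ if $\B_j \ne 0$. Hence $\B_j=0$ for some $j$.

By the observation after~\eqref{quotient}, the Betti map of the image of $\iota$ is generically an immersion. So $\ker \Omega \subseteq \ker d\iota$ on a dense subset of $U^m$. Looking at the $j$-th component, we find that $d\iota_{G,0}$ kills $\xi(x)$ for a dense set of $x \in U$. This says that $X_{0,0} \subseteq G \times \mathfrak A$ is tangent to the vector field $(v,0)$ at a Zariski dense set of points. It is then stable under $\exp(\C v)$, and so under the Zariski closure $B \ne 0$ of that group. Thus $\dim X_{B,0}+\dim B = \dim X_{0,0}$, and $(B,0)$ attains the minimum, contrary to hypothesis.
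\end{proof}

Call a sequence $x_i \in X(\Qbar)$ {\em special} if every proper closed subset of $X$ contains only finitely many of its terms, if $\hh(P(x_i)) \to 0$, and if $y(x_i)=\gamma_i+z_i$ with $\gamma_i \in \Gamma$ and $\hh_G(z_i) \to 0$.

The next lemma uses two standard results. Heights and arithmetic intersection numbers are absolute, and sums over places $v$ carry the weights of the product formula. The height of a projective subvariety is that of its Chow form.

\smallskip
\noindent{\em Arithmetic bigness} (\cite[Theorem~2.2]{yuan}, \cite[Section~5.2]{yz}). Let $\overline M$ and $\overline N$ be nef adelic $\Q$-line bundles on a projective variety of dimension $u$. If $\overline M^{u+1} > (u+1) \overline M^u \overline N$, then some multiple of $\overline M-\overline N$ has a nonzero section whose supremum norm is at most $1$ at every place.

\smallskip
\noindent{\em The product theorem} (\cite[Section~3]{faltings}, \cite{evertse}). Given $m$, $e$ and $\sigma>0$, there is a constant $C$ with the following property. Let $F \ne 0$ be a form on $(\PP^e)^m$ of multidegree $(d_1,\dots,d_m)$, with $d_j/d_{j+1} \ge C$. Suppose that its index at a point is at least $\sigma$; that is, $\sum |\kappa_j|/d_j \ge \sigma$ for each exponent $\kappa=(\kappa_1,\dots,\kappa_m)$ in its Taylor expansion there. Then the point lies in a product $\prod Y_j \ne (\PP^e)^m$ of subvarieties with $\deg Y_j \le C$ and $\sum d_j h(Y_j) \le C(h(F)+\sum d_j)$.

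\begin{lemma}
\label{large}
If $\Omega$ is positive definite at some point, then every special sequence has bounded height.
\end{lemma}

\begin{proof}
Otherwise we may assume $h(x_i) \to \infty$. The vectors $\gamma_i/\sqrt{h(x_i)}$ are bounded in the Euclidean space $\Gamma \otimes \R$. Passing to a subsequence, we may assume that
\begin{equation}
\label{cauchy}
y(x_i)/\sqrt{h(x_i)} \text{ is a Cauchy sequence for the norm } \hh_G^{1/2}.
\end{equation}

{\em Step 1: a gain independent of the approximation.} For $q \ge 1$, let $X_q \to \Xbar$ be a projective birational morphism, an isomorphism above $X$, such that $qP: X \to \PP^p$ extends to $X_q$. Let $L$ be $q^{-2}$ times the pullback of $\OO(1)$. By the theorem of Silverman and Tate~\cite[Theorem~A.1]{dgh}, the naive and canonical heights on $\A_x$ differ by $O(h(x))$. So there is $C_0$, independent of $q$, such that on $X(\Qbar)$
\begin{equation}
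\label{tate}
|h_L(x)-\hh(P(x))| \le C_0 q^{-2} h(x), \qquad h_L(x) \le C_0 h(x).
\end{equation}
For a tuple $a$ of $m$ positive integers, define semiample classes on $X_q^m$ by
$$M_a = \sum_{j=1}^m a_j^2 L_j + \sum_{j=1}^{m-1} (a_j y_j - a_{j+1} y_{j+1})^* H, \qquad N_a = \sum_{j=1}^m a_j^2 N_j.$$
Write $\one=(1,\dots,1)$.

Above a compact subset of $X(\C)$, the Fubini-Study form on $\A(\C)$ dominates a positive multiple of the Betti form. Pull back by $qP$ and divide by $q^2$. We see that on a fixed neighborhood of a point where $\Omega>0$, the natural semipositive form representing $M_\one$ dominates a fixed positive multiple of $\Omega$. Hence $M_\one^{md}$ has a positive lower bound independent of $q$.

On the other hand, \eqref{tate} gives $h_{M_\one} \le C_1 h_{N_\one}+O(1)$ on $X^m(\Qbar)$, with $C_1$ independent of $q$. So $M_\one \cdot Y \le C_1 N_\one \cdot Y$ for each curve $Y$ meeting $X^m$. A product of $md-1$ semiample classes is a nonnegative combination of such curves, whence $M_\one^{md-1} N_\one \le C_1^{md-1} N_\one^{md}$. This bound is independent of $q$. By Siu's inequality, there is a rational $c>0$ such that $M_\one - cN_\one$ is big for every $q$.

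Put $\delta=c/(2md)$, and now fix $q$ with $C_0q^{-2} \le \delta/4$. From here on, constants may depend on $q$. Let $U \subseteq X^m$ be the complement of an effective divisor in a multiple of $M_\one-cN_\one$. Suppose that $Z=\prod Z_j \subseteq X_q^m$ meets $U$, with all $Z_j$ of dimension $e \ge 1$, and put $u=me$. Then on $Z$
\begin{equation}
\label{numbers}
M_a^u \ \ge\ c\, M_a^{u-1} N_a \ \ge\ c^u N_a^u \ \ge\ c^u \prod_j a_j^{2e}.
\end{equation}
For $a=\one$ this follows from the choice of $U$ and nefness. At a smooth point of $Z$, the forms representing $M_a$ and $N_a$ are obtained from those for $a=\one$ by scaling the tangent space of $Z_j$ by $a_j$. So all the intersection numbers are multiplied by $\prod a_j^{2e}$, which gives the general case.

{\em Step 2: subvarieties of least dimension.} Embed $X_q$ in a projective space by a very ample $D$ such that $D-L-4y^*H$ and $D-N$ are ample. On $X(\Qbar)$ the heights $1+h_D$ and $h$ are comparable. Consider subvarieties $Z^{(i)} \ni x_i$ of $X_q$, given for infinitely many $i$, of a common dimension $e$, of bounded degree, and of height $o(h(x_i))$. One example is $Z^{(i)}=X_q$. Choose such a family with $e$ least, and discard the other indices. Since $Z^{(i)}=\{x_i\}$ is not allowed, $e \ge 1$. By minimality and the arithmetic B\'ezout inequality,
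\begin{itemize}
\item[$(\ast)$] there do not exist, for infinitely many $i$, hypersurfaces of bounded degree and of height $o(h(x_i))$ that contain $x_i$ but not $Z^{(i)}$.
\end{itemize}

A nonzero polynomial of bounded degree is nonzero at an integer point of bounded size. So after passing to a subsequence we may fix coordinates $W_0,W_1,\dots$ such that $W_0(x_i) \ne 0$ and such that $W_0,\dots,W_e$ have no common zero on $Z^{(i)}$. They define a finite map $\rho: Z^{(i)} \to \PP^e$. Each remaining $W_l$ satisfies on $Z^{(i)}$ an irreducible homogeneous equation $Q_l(W_0,\dots,W_e,W_l)=0$, monic in $W_l$. It divides a specialization of the Chow form, so it has bounded degree and height $O(1+h(Z^{(i)}))$. By $(\ast)$ we may assume that $\partial Q_l/\partial W_l$ is nonzero at $x_i$ for all $l$. Then the $Q_l$ define $Z^{(i)}$ near $x_i$, and $\rho$ is \'etale at $x_i$.

We need a quantitative form of this. Use affine coordinates $w_l=W_l/W_0$, and put $\|w\|_v=\max_l |w_l|_v \ge 1$. Let $|Q|_v \ge 1$ be the largest absolute value of a coefficient of the $Q_l$, and let $b$ bound their degrees. By Hensel's lemma or Rouch\'e's theorem, $\rho$ has a $v$-adic analytic inverse through $x_i$ on the open polydisc of radius
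$$r_v = C_v^{-1} \min_l \left( \frac{|\partial Q_l/\partial w_l\,(x_i)|_v}{|Q|_v \|x_i\|_v^b} \right)^2 \le 1,$$
where $C_v$ is $1$ at finite places and a large constant at infinite ones. Since the $Q_l$ are homogeneous and monic,
\begin{equation}
\label{roots}
\|w\|_v \le C_v |Q|_v \|\rho(w)\|_v \quad \text{on } Z^{(i)}.
\end{equation}
The product formula gives
\begin{equation}
\label{radii}
\sum_v \log (1/r_v) = O(h(x_i)), \qquad \sum_v \log (C_v|Q|_v) = O(1+h(Z^{(i)})).
\end{equation}

{\em Step 3: a small section.} Choose indices $i_1<\dots<i_m$ one after another, so that $x=(x_{i_1},\dots,x_{i_m})$ lies in $U$ and $h(x_{i_{j+1}})/h(x_{i_j}) \ge i_1$. Take $T \ge i_1 h(x_{i_m})$, and put
$$a_j = \left\lfloor \sqrt{T/h(x_{i_j})} \right\rfloor, \quad Z_j=Z^{(i_j)}, \quad Z=\prod_j Z_j, \quad \Theta=\sum_j a_j^2 (1+h(Z_j)).$$
We let $i_1 \to \infty$; implied constants do not depend on these choices. Then $a_j^2 h(x_{i_j}) \sim T$ and $\Theta=o(T)$.

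Give $H$ its canonical metric, and give $L$, $N$, $D$ the metrics induced by the maximum norm on projective space. All are nef. By~\eqref{cauchy}, $\hh_G(a_j y(x_{i_j})-a_{j+1}y(x_{i_{j+1}}))=o(T)$. Together with~\eqref{tate}, this yields
\begin{equation}
\label{negative}
h_{M_a-\delta N_a}(x) \le -\delta T/2
\end{equation}
for large $i_1$.

Put $D_a=\sum a_j^2 D_j$. The parallelogram law is an isometry for canonical metrics, and gives
$$D_a-M_a = \sum_{j=1}^{m-1} (a_j y_j+a_{j+1}y_{j+1})^*H + \sum_{j=1}^m a_j^2\, (D-L-b_j\, y^*H)_j$$
with $b_j \in \{2,4\}$. Take products of powers of fixed generating sections of $H$ and of multiples of the ample classes here. For sufficiently divisible $\ell$, we obtain finitely many sections $z$ generating $\ell(D_a-M_a)$, with
\begin{equation}
\label{generators}
\sum_v \sup \left| \log \max_z \|z\|_v \right| = O\Big(\ell \sum_j a_j^2\Big).
\end{equation}
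The same holds for $D_a-N_a$ and for $D_a-M_a+\delta N_a$.

Let $\overline M(\tau)$ denote $\overline M$ with its archimedean metrics multiplied by $\exp(-\tau)$. By~\eqref{generators}, an intersection number of nef adelic bundles on $Z$ does not decrease when $\overline M_a$ or $\overline N_a$ is replaced by $\overline D_a(C\sum a_j^2)$, for a suitable constant $C$. Expanding the top power of the latter on the product $Z$ gives
$$\overline M_a^u\, \overline N_a = O\Big(\Theta \prod_j a_j^{2e}\Big).$$
By~\eqref{numbers} and the choice of $\delta$, for $\tau \ge 0$ we have on $Z$
\begin{align*}
\frac{\overline M_a(\tau)^{u+1}}{u+1} - \delta\, \overline M_a(\tau)^u\, \overline N_a
&\ge \tau \left( M_a^u - u\delta M_a^{u-1}N_a \right) - \delta\, \overline M_a^u\, \overline N_a \\
&\ge \left( \tfrac12 c^u \tau - O(\Theta) \right) \prod_j a_j^{2e}.
\end{align*}
This is positive for some $\tau=O(\Theta)$. Arithmetic bigness provides a nonzero section $s$ of $\ell(M_a-\delta N_a)$ on $Z$, with $\ell$ as divisible as we wish, such that $\sum_v \log \sup \|s\|_v \le O(\ell\Theta)$.

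{\em Step 4: the index.} Expand $s$ at $x$ in the coordinates given by $\rho$. Among the exponents that occur, choose $\kappa$ minimizing $\sigma := \sum |\kappa_j|/(\ell a_j^2)$. Its coefficient $s_\kappa$ is a well defined nonzero element of the fiber of $\ell(M_a-\delta N_a)$ at $x$.

For each of the generators $z$ of $\ell(D_a-M_a+\delta N_a)$, the section $sz$ of $\ell D_a$ has $\kappa$-th coefficient $s_\kappa z(x)$. Trivialize $\ell D_a$ by powers of $W_0$, and apply Cauchy's inequality on the product of the polydiscs of Step~2. By~\eqref{roots}, on the $j$-th polydisc $\|w\|_v \le C_v^2 |Q|_v \|x_{i_j}\|_v$. Adding a subscript $j$ to the data of $Z_j$, we get
$$\|s_\kappa\|_v \|z(x)\|_v \le \sup \|s\|_v \cdot \sup \|z\|_v \cdot \prod_j (C_v^2 |Q_j|_v)^{\ell a_j^2}\, r_{j,v}^{-|\kappa_j|}.$$
At each place choose $z$ with $\|z(x)\|_v$ largest. Take logarithms and sum over $v$, using~\eqref{radii} and~\eqref{generators}:
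$$-\ell\, h_{M_a-\delta N_a}(x) \le O(\ell\Theta) + O\Big(\sum_j |\kappa_j| h(x_{i_j})\Big) \le o(\ell T)+O(\sigma \ell T).$$
By~\eqref{negative}, $\sigma$ is bounded below by a positive constant.

Choose a generator with $z(x) \ne 0$, and let $F$ be the norm of $sz$ under the finite map $Z \to (\PP^e)^m$. The degree $b'$ of this map is bounded, and $F$ is a nonzero form of multidegree $(b'\ell a_j^2)_j$. By the Cayley-Hamilton theorem, $sz$ divides the pullback of $F$. As the map is \'etale at $x$, the index of $F$ at $\rho(x)$ is at least $\sigma/b'$. The coefficients of $F$ are bounded by its supremum on the unit polydisc, so~\eqref{roots}, \eqref{radii} and~\eqref{generators} give $h(F)=O(\ell\Theta)$.

Since $a_j/a_{j+1} \to \infty$, the product theorem applies. For some $j$, the point $\rho(x_{i_j})$ lies on a proper subvariety of $\PP^e$, hence on a hypersurface, of bounded degree and of height $O(\Theta/a_j^2)=o(h(x_{i_j}))$. The equation of this hypersurface does not vanish on $Z_j$. As $i_1$ is arbitrarily large, this contradicts $(\ast)$.
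\end{proof}

The next lemma is purely geometric.

\begin{lemma}
\label{monodromy}
Suppose $d=g$, and let $U \subseteq X(\C)$ be a nonempty open set on which $\omega$ is positive definite. Then no holomorphic $1$-form $\alpha$ on $X(\C)$ has constant nonzero length on $U$ with respect to $\omega$.
\end{lemma}

\begin{proof}
Work on the universal cover $\tilde X$, with a base point $x_0$ above $U$. Let $V=H_1(\A_{x_0},\C)$, with the symplectic form $E$ of the polarization. We regard $\beta$ as a map from $\tilde X$ to the real points of $V$. The kernel $F_x$ of $V \to \Lie \A_x$ is Lagrangian, and $V=F_x \oplus \overline F_x$. The affine subspace $\Lambda_x=\beta(x)+F_x$ is the fiber above a logarithm of $P(x)$, so it varies holomorphically. The fundamental group acts on $V$ by affine symplectic maps, and $\Lambda_{\gamma x}=\gamma \Lambda_x$.

Let $\mathcal G$ be the Zariski closure of this group of affine maps, and let $\mathcal G_0$ be the identity component of its group of linear parts. Since $\A$ has no constant part, $\mathcal G_0$ is semisimple and fixes no nonzero vector~\cite[Section~4]{deligne}. Since moreover $P$ generates, Andr\'e's theorem~\cite[Theorem~3]{andre} says that $\mathcal G$ contains all translations of $V$.

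For $b \in \Lambda_x$, let $u_{x,b}: T_x\tilde X \to V/F_x$ be the derivative, modulo $F_x$, of a local section of $\Lambda$ passing through $b$. It does not depend on the section, because the derivative at $x$ of a smooth section of $F$ vanishing at $x$ lies in $F_x$. Using holomorphic sections, we see that $u_{x,b}$ is complex linear, holomorphic in $(x,b)$, and affine in $b$. Using the section $\beta$, we see that $\omega$ is the pullback by $u_{x,\beta(x)}$ of the polarization form on $\Lie \A_x$. Where $u_{x,b}$ is invertible, define $a(x,b) \in F_x$ by
$$\alpha_x(w)=E(u_{x,b}(w),a(x,b)) \qquad \text{for all } w.$$
If $\alpha$ has constant nonzero length, then for $x$ near $x_0$
$$E\big(a(x,\beta(x)),\overline{a(x,\beta(x))}\big)=c \ne 0.$$

For $x$ and $x'$ near $x_0$, the spaces $\Lambda_x$ and $\overline{\Lambda}_{x'}$ meet in one point $b$. The function
$$\Phi(x,x')=E\big(a(x,b),\overline{a(x',\bar b)}\big)$$
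is holomorphic in $x$, antiholomorphic in $x'$, and equal to $c$ on the diagonal. Hence it is constant. The formula for $\Phi(x,x_0)$ makes sense outside a proper analytic subset of $\tilde X$, and by analytic continuation it gives $c$ there.

For $\phi \in \mathcal G$ with linear part $\phi_0$, put
$$\Psi(\phi)=E\big(\phi_0\, a(x_0,\phi^{-1}b),\overline{a(x_0,\bar b)}\big), \qquad \{b\}=\phi\Lambda_{x_0} \cap \overline{\Lambda}_{x_0}.$$
This formula defines a regular function on a Zariski open neighborhood of the identity. Since $\alpha$ is single-valued on $X(\C)$, for each monodromy element $\gamma$ in this neighborhood we have $\Psi(\gamma)=\Phi(\gamma x_0,x_0)=c$. So $\Psi=c$ identically.

Given $\phi_0 \in \mathcal G_0$ near the identity, take $\phi$ to be the affine map with linear part $\phi_0$ that fixes $\beta(x_0)$. It lies in $\mathcal G$, and $b=\beta(x_0)$. Writing $a=a(x_0,\beta(x_0))$, we obtain $E(\phi_0 a,\bar a)=c$, first near the identity and then on all of $\mathcal G_0$. The average of $\phi_0 a$ over a maximal compact subgroup is fixed by $\mathcal G_0$, so it is zero. Thus $c=0$, a contradiction.
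\end{proof}

\begin{lemma}
\label{bounded}
If $\Omega$ is positive definite at some point, then no special sequence has bounded height.
\end{lemma}

\begin{proof}
Suppose that $x_i$ is one. Choose a number field $k$ over which all our data are defined, with $\Gamma \otimes \Q \subseteq G(k) \otimes \Q$. Let $O_i$ be the $\Gal(\Qbar/k)$-orbit of $x_i$, and let $\nu_i$ be the uniform probability measure on it. After passing to a subsequence, $\gamma_i$ converges in $\Gamma \otimes \R$ and $\nu_i$ converges weakly on $\Xbar(\C)$. Let $\nu$ be the restriction of the limit to $X(\C)$.

Consider the section $\big((y_j-y_{j+1})_j,(P_j)_j\big)$ of $G^{m-1} \times \prod \A_j$ over $X^m$. For positive integers $t_j$, polarize the $j$-th copy of $G$ by $t_jH$. The Betti form then pulls back to $\Omega_t$, and $\Omega_t^{md} \ne 0$. The equidistribution theorem of K\"uhne~\cite[Theorem~1]{kuhneequi} and Yuan and Zhang~\cite[Theorem~6.2.3]{yz} says in this situation that the Galois orbits of a generic sequence in $X^m$, along which the canonical height of the section tends to $0$, converge to the probability measure proportional to $\Omega_t^{md}$.

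Conjugation changes $\gamma_i$ only by torsion. So the height of our section tends to $0$ uniformly on $O_{i_1} \times \dots \times O_{i_m}$ as all indices tend to infinity. By choosing the indices one after another, we can make this whole product avoid any given proper closed subset of $X^m$. There are countably many such subsets, so there is a sequence of products such that any choice of one point from each is generic and of height tending to $0$. Each product is a union of Galois orbits, and its uniform measure is $\nu_{i_1} \otimes \dots \otimes \nu_{i_m}$. It follows that
\begin{equation}
\label{product}
\Omega_t^{md} = c(t)\, \nu^{\otimes m}
\end{equation}
for some $c(t)>0$. The left side is polynomial in $t$. Hence so is $c(t)$, and~\eqref{product} holds for all real $t$.

Suppose $d>g$. Then $\omega$ has a null vector $w \ne 0$ at every point $x$, and $(w,\dots,w)$ is a null vector of $\Omega$ at $(x,\dots,x)$. By~\eqref{product}, the ball of radius $\eta$ about $x$ has $\nu$-measure $o(\eta^{2d})$ as $\eta \to 0$. Since this holds for every $x$, we get $\nu=0$, which is absurd.

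Therefore $d=g$, and $\omega>0$ on a nonempty open set $U$. For $x \in U$ let $R(x)=dy_x \circ dy_x^*$, where the adjoint is taken with respect to $\omega$ and $\theta$. It is a Hermitian endomorphism of $\Lie G$. For $t=(\lambda,0,\dots,0)$ we have on $U^m$
$$\Omega_t^{md}/\Omega_0^{md} = \det\big(1+\lambda(R(x_1)+R(x_2))\big).$$
By~\eqref{product}, this does not depend on $(x_1,x_2) \in U^2$. So $\tr (R(x_1)+R(x_2))^2$ is a constant $c$. Taking $x_1=x_2$ gives $\tr R(x)^2=c/4$, and then
$$\tr (R(x_1)-R(x_2))^2 = c/2+c/2-c=0.$$
Thus $R$ is constant on $U$. Let $\alpha$ be the pullback by $y$ of a nonzero invariant holomorphic $1$-form on $G$. It has constant length on $U$, and it is nonzero because $y$ is dominant. This contradicts Lemma~\ref{monodromy}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{small}]
Take a counterexample with $n+g$ least, and let $(B,\B)$ attain the minimum in~\eqref{gao}. A dense open subset $X'$ of $X_{B,\B}$ carries a dominant map $y'$ to $G/B$, an abelian scheme with no constant part, and a section $P'$ with $r(P')=g-\dim \B$. By~\eqref{gao} and~\eqref{quotient},
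$$r(y',P') = \dim X' = r(y,P)-\dim B-\dim \B < (n-\dim B)+(g-\dim \B).$$
Passing to a quotient multiplies canonical heights by at most a constant, so $X'$ is again a counterexample, for the image of $\Gamma$. Hence $(B,\B)=(0,0)$.

Replacing $X$ by $X'$, we are in the situation of Lemma~\ref{positive}, so $\Omega$ is positive definite somewhere. Since $X$ has only countably many proper closed subsets, the failure of the theorem yields a special sequence. This is impossible by Lemmas \ref{large} and~\ref{bounded}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If $r(X)=n+g$, the Betti map is a submersion on an open subset of $X(\C)$. The points with rational Betti coordinates are dense there, and they lie in $\Gamma \times \A\tors$.

Conversely, suppose that the intersection is dense for every $\epsilon$. Change the base to a smooth open subset of $X$, so that $X$ becomes a section $(y,P)$. After a generically finite base change and an isogeny, $\A=G_0 \times \A'$, where $G_0$ is an abelian variety over $\Qbar$ and $\A'$ has no constant part. Replacing $G$, $\Gamma$, $\A$ by $G \times G_0$, $\Gamma \times G_0(\Qbar)\tors$, $\A'$, we may assume that $\A$ has no constant part. None of this changes the Betti rank or $n+g$.

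By the theorem of Poonen and Zhang, the closure of $y(X)$ is a translate of an abelian subvariety by a point of $\Gamma$. Since every $X-\gamma$ generates, $y$ is dominant. For each $\B$, the variety $X_{G,\B}$ generates the universal family over its image in the moduli space, and it has dense torsion points. The theorem of Gao and Habegger~\cite[Theorem~1.1]{gh} gives $\dim X_{G,\B} \ge g-\dim \B$. So~\eqref{gao}, applied to $P$ alone, shows that $r(P)=g$. Theorem~\ref{small} now gives $r(y,P)=n+g$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{rational}]
Suppose that these points are dense, and let $\Gamma$ be the division group of $G(k)$. By Mordell-Lang, after a translation by a point of $G(k)$, the map $y$ dominates an abelian subvariety $B$. Theorem~\ref{main}, applied to the section $(y,P)$ of $B \times \A$ and to $\Gamma \cap B$, gives $\dim X \ge \dim B+g$, contrary to hypothesis.
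\end{proof}

\section{Conjecture}

Theorem~\ref{main} treats the two factors differently: both the group $\Gamma$ and the small perturbations are confined to $G$. One expects that neither restriction is needed.

Let $\A \to S$ be an abelian scheme of relative dimension $g$, and assume that all endomorphisms of its geometric generic fiber are defined over $S$. Let $\Sigma$ be a finitely generated group of sections, stable under these endomorphisms. Let $\Sigma_\epsilon$ be the set of points $\gamma+z$ in the fibers $\A_s(\Qbar)$ such that $\hh(z) \le \epsilon$ and some positive multiple of $\gamma$ is the value at $s$ of a section in $\Sigma$. The following statement combines a case of Pink's conjecture~\cite{pink} with the relative Bogomolov conjecture of Dimitrov, Gao and Habegger~\cite{dghrelative}, which is the case $\Sigma=0$.

\begin{conj}
Let $X \subseteq \A$ be a closed subvariety dominating $S$, such that $qX-\gamma$ generates for all $q \ge 1$ and $\gamma \in \Sigma$. If $\dim X<g$, then $X(\Qbar) \cap \Sigma_\epsilon$ is not Zariski dense in $X$ for some $\epsilon>0$.
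\end{conj}

For constant sections, our argument leaves only the case $\Sigma=0$ to be proved.

\begin{prop}
If the relative Bogomolov conjecture holds, then Theorem~\ref{main} remains true with $\A\tors$ replaced by $\{\, z \in \A(\Qbar) \mid \hh(z) \le \epsilon \,\}$. This stronger statement holds unconditionally when $\A$ is a fiber product of elliptic schemes.
\end{prop}

\begin{proof}
In the proof of Theorem~\ref{main}, torsion was needed only for the inequalities $\dim X_{G,\B} \ge g-\dim \B$; elsewhere small height suffices. The relative Bogomolov conjecture gives the same inequalities from the density of small points. For fiber products of elliptic schemes it is a theorem of K\"uhne~\cite{kuhneelliptic}, and quotients of such products are again such products, up to isogeny and base change.
\end{proof}

\begin{rem}
We do not prove the conjecture for nonconstant sections. Lemmas \ref{large} and~\ref{bounded} compare points lying above different points of the base, and this is possible because their $G$-coordinates belong to one group. Values of nonconstant sections in different fibers cannot be subtracted, and we know no substitute for the classes $(a_jy_j-a_{j+1}y_{j+1})^*H$.
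\end{rem}

\begin{thebibliography}{99}

\bibitem{andre} Y.~Andr\'e, Mumford-Tate groups of mixed Hodge structures and the theorem of the fixed part, {\em Compositio Math.} {\bf 82} (1992).

\bibitem{acz} Y.~Andr\'e, P.~Corvaja and U.~Zannier, The Betti map associated to a section of an abelian scheme, {\em Invent. Math.} {\bf 222} (2020).

\bibitem{bc} F.~Barroero and L.~Capuano, Unlikely intersections in families of abelian varieties and the polynomial Pell equation, {\em Proc. London Math. Soc.} {\bf 120} (2020).

\bibitem{bcgt} F.~Barroero, L.~Capuano, T.~Ge and F.~Tropeano, Degeneracy loci and unlikely intersections in abelian schemes, arXiv:2610.06518.

\bibitem{deligne} P.~Deligne, Th\'eorie de Hodge II, {\em Publ. Math. IH\'ES} {\bf 40} (1971).

\bibitem{dgh} V.~Dimitrov, Z.~Gao and P.~Habegger, Uniformity in Mordell-Lang for curves, {\em Ann. of Math.} {\bf 194} (2021).

\bibitem{dghrelative} V.~Dimitrov, Z.~Gao and P.~Habegger, A consequence of the relative Bogomolov conjecture, {\em J. Number Theory} {\bf 230} (2022).

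\bibitem{evertse} J.-H.~Evertse, An explicit version of Faltings' product theorem and an improvement of Roth's lemma, {\em Acta Arith.} {\bf 73} (1995).

\bibitem{faltings} G.~Faltings, Diophantine approximation on abelian varieties, {\em Ann. of Math.} {\bf 133} (1991).

\bibitem{gao} Z.~Gao, Generic rank of Betti map and unlikely intersections, {\em Compositio Math.} {\bf 156} (2020).

\bibitem{ggk} Z.~Gao, T.~Ge and L.~K\"uhne, The uniform Mordell-Lang conjecture, arXiv:2105.15085.

\bibitem{gh} Z.~Gao and P.~Habegger, The relative Manin-Mumford conjecture, arXiv:2303.05045.

\bibitem{ge} T.~Ge, Intersecting subvarieties of abelian schemes with group subschemes I, preprint, 2024.

\bibitem{hly} Z.~Han, W.~Luo and J.~Yu, Uniform Mordell-Lang conjecture for semiabelian varieties, arXiv:2609.17233.

\bibitem{kuhneequi} L.~K\"uhne, Equidistribution in families of abelian varieties and uniformity, arXiv:2101.10272.

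\bibitem{kuhneelliptic} L.~K\"uhne, The relative Bogomolov conjecture for fibered products of elliptic curves, {\em J. reine angew. Math.} (2023).

\bibitem{liu} L.~Liu, Mordell-Lang plus geometric Bogomolov, arXiv:2609.38001.

\bibitem{mz} D.~Masser and U.~Zannier, Torsion anomalous points and families of elliptic curves, {\em Amer. J. Math.} {\bf 132} (2010).

\bibitem{openai} OpenAI, The abelian Zilber-Pink conjecture, preprint, September 2026, github.com/openai/math.

\bibitem{pink} R.~Pink, A common generalization of the conjectures of Andr\'e-Oort, Manin-Mumford, and Mordell-Lang, preprint, 2005.

\bibitem{poonen} B.~Poonen, Mordell-Lang plus Bogomolov, {\em Invent. Math.} {\bf 137} (1999).

\bibitem{remond} G.~R\'emond, Approximation diophantienne sur les vari\'et\'es semi-ab\'eliennes, {\em Ann. Sci. \'Ecole Norm. Sup.} {\bf 36} (2003).

\bibitem{ullmo} E.~Ullmo, Positivit\'e et discr\'etion des points alg\'ebriques des courbes, {\em Ann. of Math.} {\bf 147} (1998).

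\bibitem{vojta} P.~Vojta, Siegel's theorem in the compact case, {\em Ann. of Math.} {\bf 133} (1991).

\bibitem{yuan} X.~Yuan, Big line bundles over arithmetic varieties, {\em Invent. Math.} {\bf 173} (2008).

\bibitem{yz} X.~Yuan and S.~Zhang, Adelic line bundles on quasi-projective varieties, arXiv:2105.13587.

\bibitem{zhangsmall} S.~Zhang, Equidistribution of small points on abelian varieties, {\em Ann. of Math.} {\bf 147} (1998).

\bibitem{zhangdivision} S.~Zhang, Distribution of almost division points, {\em Duke Math. J.} {\bf 103} (2000).

\end{thebibliography}

\end{document}
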